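\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\ov}{\overline}
\newcommand{\pa}{\partial}
\newcommand{\G}{\Gamma}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title{\bf Uniqueness and stability for point-source inverse backscattering\\
with phased or phaseless near-field data}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This paper studies the recovery of a compactly supported potential in $\R^n$ from point-source
backscattering data, for which the receiver is placed at the source. For real potentials, the imaginary
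part of these data is equivalent to the intensity of the total field averaged over all incident plane waves.
We prove that the imaginary part alone determines every bounded, real or absorbing potential, provided
that the source positions do not lie in the zero set of a nontrivial real-analytic function. This covers
every open set and every smooth, non-analytic hypersurface outside the scatterer. An interval of wave
numbers is used if $n\ge3$, and a single wave number suffices if $n=2$. No smallness, genericity or angular
control of the potentials is assumed. The proof continues the data along lines and separates terms with
different oscillations at infinity, which converts backscattering into forward scattering.
Further, in three dimensions we obtain uniqueness from finite-time data on an open set, and Lipschitz
stability on bounded subsets of $W^{2,\infty}$ for an open and dense set of measurement surfaces.
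The case of exactly one sphere is not settled.
\end{abstract}

\section{Introduction}\label{sec1}

In radar, sonar, ultrasonic testing and zero-offset seismic exploration, a single device often emits a wave
and records its echo before moving to the next position. The inverse backscattering problem asks whether
such measurements identify the medium when multiple scattering is taken into account.

We work in $\R^n$, $n\ge2$. Let $D$ be a bounded open set whose exterior $D_e:=\R^n\setminus\ov D$ is
connected. A potential $V\in L^\infty(\R^n)$ is called \emph{admissible} if $V=0$ outside $D$ and
$\Im V\le0$. For a wave number $k>0$, the incident field of a point source at $x\in D_e$ is
\[
\Phi_x(z):=\frac i4\Big(\frac{k}{2\pi|x-z|}\Big)^{\alpha}H^{(1)}_\alpha(k|x-z|),\qquad \alpha:=\frac{n-2}2 .
\]
The scattered field $u^s=u^s(\cdot,x)$ is the solution of
\begin{equation}\label{eq-model}
(-\Delta+V-k^2)u^s=-V\Phi_x\ \ \mbox{in }\R^n,\qquad
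\lim_{r=|z|\to\infty}r^{\frac{n-1}2}(\pa_ru^s-iku^s)=0,
\end{equation}
and the \emph{backscattering data} are
\[
B_V(x,k):=u^s(x,x).
\]

Problem (\ref{eq-model}) is well posed (see, e.g., \cite{CK}). More precisely, let
$R_kf(y):=\int\Phi_y(z)f(z)dz$. Then $T_V:=(I+R_kV)^{-1}$ is bounded on $C(\ov D)$ and on $L^2(D)$, depends
real-analytically on $k>0$, and maps an incident field to the total field in $D$. With the bilinear form
\[
\tau_V(f,g):=\int_D f\,V\,T_Vg\,dz
\]
we have $B_V(x,k)=-\tau_V(\Phi_x,\Phi_x)$. Let $u(\cdot,d)$ be the total field of the plane wave
$e_d(z):=e^{ikd\cdot z}$, $d\in\Sp^{n-1}$. Its far-field pattern $u^\infty(\hat x,d)$ is a fixed nonzero
multiple of $\tau_V(e_{-\hat x},e_d)$. For real $V$ the Helmholtz--Kirchhoff identity (cf. \cite{AHN,GP}) reads
\begin{equation}\label{eq-int}
\Im B_V(x,k)=c_n\int_{\Sp^{n-1}}\big(|u(x,d)|^2-1\big)ds(d),\qquad c_n:=\frac{\pi k^{n-2}}{2(2\pi)^n}.
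\end{equation}
Thus $\Im B_V$ is a phaseless quantity. It is what a single passive sensor measures in isotropic noise,
and in quantum mechanics it gives the local density of states.

Uniqueness in inverse backscattering is a long-standing question; see \cite{GL} for a recent discussion.
For far-field data, generic and local results were proved by Eskin and Ralston \cite{ER}, Stefanov \cite{St}
and Melrose and Uhlmann \cite{MU}. Rakesh and Uhlmann \cite{RU14} proved uniqueness when the difference of
the two potentials is angularly controlled, that is, when its angular derivatives are bounded by the
difference itself in $L^2$ on each sphere. In \cite{RU15} they studied the point-source problem in $\R^3$,
with sources on a sphere and a finite observation time, and proved uniqueness under the same condition.
Bl{\aa}sten \cite{Bl} obtained stability estimates in that setting. To our knowledge, uniqueness for
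unrestricted pairs of potentials has not been established for any set of source positions in $D_e$.

Two related problems are easier when the sources fill an open set. The boundary of an obstacle is revealed
by the blow-up of $u^s(x,x)$ \cite{Po}. For a refractive index in $\R^3$ known at all frequencies, the limit
$k\to0$ is linear and leads to a Riesz potential, following Lavrentiev \cite{La}.
Neither mechanism is available for a bounded potential. As for the imaginary part of the Green function,
local uniqueness on a closed surface was proved in \cite{AHN}, and global uniqueness was proved for planes
and lines in \cite{N24,NN} and for two surfaces in \cite{MH}. These results use all \emph{pairs} of sensor
positions, whereas (\ref{eq-int}) contains only the diagonal.

Our starting point is the uniqueness proof of Xu, Zhang and Zhang \cite{XZZ} for locally rough surfaces
with phaseless data, which builds on Novikov \cite{N15}. They continue the intensity analytically from an open
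set to infinity. Along each ray it then splits into terms with different oscillations, among them the
far-field pattern and its complex conjugate, and these terms can be separated. We use this splitting twice.
First, as in \cite{XZZ,N15,N24}, it recovers $B_V$ from $\Im B_V$. Second, we apply it to the response of the
medium to a \emph{standing} spherical wave. When the centre of this wave moves along a line, the response is
an entire function consisting of two oscillating terms and a non-oscillating one. The oscillating terms
are the backscattering data at the two ends of the line, and by Liouville's theorem they determine the third
term. That term describes forward scattering, which can be inverted.

In this way we prove that $\Im B_V$ determines every admissible potential if it is known on an open set or
on any smooth hypersurface that is not real-analytic. One wave number is enough for $n=2$, and an interval
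is enough for $n\ge3$ (Theorem \ref{thm-main}). We also show that no nonzero potential is invisible
from a flat array at a fixed frequency (Theorem \ref{thm-flat}) and that a finite observation time suffices
on open sets in $\R^3$ (Theorem \ref{thm-time}). Although these proofs use analytic continuation, the
problem on a closed surface in $\R^3$ turns out to be Lipschitz stable, and the estimate persists under
$C^1$-small deformations of the surface (Theorem \ref{thm-stab}).
We do not settle the problem for the single sphere of \cite{RU15}, nor the far-field problem.

Section \ref{sec2} contains the uniqueness results and Section \ref{sec3} the stability estimate.
Section \ref{sec4} lists the questions left open. A high-frequency expansion needed in Section \ref{sec3}
is proved in Appendix \ref{app}.

We finish by fixing notation. Write $\hat f(\xi):=\int f(z)e^{i\xi\cdot z}dz$. The standing wave centred at
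$x\in\R^n$ is
\begin{equation}\label{eq-Psi}
\Psi_x:=\Im\Phi_x=c_n\int_{\Sp^{n-1}}e^{-ikd\cdot x}e_d\,ds(d).
\end{equation}
We use Agmon's estimate \cite{Ag} in the form
\begin{equation}\label{eq-Agmon}
\|R_kf\|_{L^2(D)}\le Ck^{-1}\|(1+|z|)f\|_{L^2(\R^n)},\qquad k\ge1 .
\end{equation}
Smooth means $C^\infty$, and the value of $C$ may change from line to line.

\section{Uniqueness for the inverse backscattering problem}\label{sec2}

Call $X\subset D_e$ a \emph{determining set} if every real-analytic function on $D_e$ that vanishes on $X$ is
identically zero.

\begin{lemma}\label{lem-sets}
The following subsets of $D_e$ are determining:
\begin{enumerate}
\item[(i)] a nonempty open set;
\item[(ii)] a smooth embedded hypersurface which fails to be real-analytic at some point;
\item[(iii)] a union of infinitely many spheres $\{|x|=r_j\}$ in a closed shell $\{a\le|x|\le b\}\subset D_e$.
\end{enumerate}
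\end{lemma}

\begin{proof}
Case (i) holds since $D_e$ is connected. Case (iii) reduces to (i) by the identity theorem on each radial
segment. For (ii) we use Malgrange's theorem \cite[Chapter VI, Proposition 3.11]{Ma}: a germ of a smooth
manifold contained in a real-analytic germ of the same dimension is a germ of a real-analytic manifold.
The zero set of a nontrivial real-analytic function has dimension at most $n-1$, so every smooth
hypersurface contained in it is real-analytic.
\end{proof}

We shall use the classical uniqueness theorem for full far-field data. It is proved in \cite{SU,Na,N88} for
$n\ge3$. For $n=2$ it follows from \cite{Bu,BIY} and the standard equivalence of far-field data and Cauchy
data on a large circle.

\begin{theorem}\label{thm-full}
Let $n\ge2$ and fix $k>0$. If two admissible potentials have the same far-field pattern
$u^\infty(\hat x,d)$ for all $\hat x,d\in\Sp^{n-1}$, then they coincide.
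\end{theorem}

\begin{lemma}\label{lem-id}
The form $\tau_V$ is symmetric. For admissible $V_1,V_2$ and $f,g\in C(\ov D)$,
\begin{equation}\label{eq-id}
\tau_{V_1}(f,g)-\tau_{V_2}(f,g)=\int_D(V_1-V_2)\,T_{V_1}f\;T_{V_2}g\,dz .
\end{equation}
\end{lemma}

\begin{proof}
If $v=T_Vf$ and $w=T_Vg$, then $\tau_V(f,g)=\int Vvw+\int Vw\,R_k(Vv)$. This is symmetric because the kernel of
$R_k$ is. Now let $v=T_{V_1}f$ and $w=T_{V_2}g$. Then
\[
\tau_{V_1}(f,g)=\int_DV_1v\,\big(w+R_k(V_2w)\big)dz,\qquad
\tau_{V_2}(f,g)=\int_D\big(v+R_k(V_1v)\big)V_2w\,dz,
\]
and the terms containing $R_k$ cancel in the difference.
\end{proof}

We next describe the splitting along a line. Fix $k>0$, let $\beta$ be any bounded bilinear form on
$C(\ov D)$, and put
\[
F(x):=\beta(\Phi_x,\Phi_x),\qquad x\in D_e .
\]
This function is real-analytic in $D_e$. Consider the line $x(t)=x_0+t\theta$ with $\theta\in\Sp^{n-1}$, and set
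\[
\rho(t,z):=t\Big(1-\frac{2\theta\cdot(z-x_0)}t+\frac{|z-x_0|^2}{t^2}\Big)^{1/2}
\]
with the principal square root. There is $t_0$, depending only on $D$ and $x_0$, such that for all
$z\in\ov D$ the function $\rho(\cdot,z)$ is holomorphic in $|t|>t_0$ and satisfies
\[
|\rho-t|\le C,\qquad |\rho|\ge1,\qquad|\arg(\rho/t)|\le\pi/4 .
\]
For real $s>t_0$ we have $\rho(\pm s,z)=\pm|x(\pm s)-z|$.

On the Riemann surface of the logarithm define
\[
h_+(r):=\frac i4\Big(\frac k{2\pi r}\Big)^\alpha H^{(1)}_\alpha(kr),\qquad
h_-(r):=-\frac i4\Big(\frac k{2\pi r}\Big)^\alpha H^{(2)}_\alpha(kr).
\]
We need three standard facts \cite[Sections 10.2, 10.11 and 10.17]{NIST}:
\begin{enumerate}
\item[(a)] $h_+-h_-$ is an even entire function, equal to $2i\Im h_+$ for $r>0$;
\item[(b)] $h_-(re^{-i\pi})=(-1)^nh_+(r)$;
\item[(c)] $|h_\pm(r)|\le C|r|^{-(n-1)/2}e^{\mp k\Im r}$ for $|r|\ge1$ and $|\arg r|\le3\pi/4$.
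\end{enumerate}
Let $\Lambda$ be the part of this Riemann surface where $|t|>t_0$; it is connected. With the convention
$\arg\rho=\arg t+\arg(\rho/t)$, the maps $\varphi_\pm(t):=h_\pm(\rho(t,\cdot))$ are holomorphic from $\Lambda$
to $C(\ov D)$. By (c),
\begin{equation}\label{eq-phi}
\|\varphi_\pm(t)\|_{C(\ov D)}\le C|t|^{-(n-1)/2}e^{\mp k\Im t},\qquad |\arg t|\le\pi/2 .
\end{equation}
Define
\[
F_\pm:=\beta(\varphi_\pm,\varphi_\pm),\qquad F_0:=\beta(\varphi_+,\varphi_-)+\beta(\varphi_-,\varphi_+),\qquad
E:=\beta(\varphi_+-\varphi_-,\varphi_+-\varphi_-).
\]
Then
\begin{equation}\label{eq-split}
E=F_++F_--F_0\quad\mbox{on }\Lambda .
\end{equation}
Since $\rho^2$ is a polynomial in $t$, fact (a) shows that $E$ extends to an entire function of $t$, and
\begin{equation}\label{eq-E}
E(t)=-4\beta(\Psi_{x(t)},\Psi_{x(t)}),\qquad t\in\R .
\end{equation}
By (b), the terms $F_\pm$ are given by $F$ at the two ends of the line:
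\begin{equation}\label{eq-ends}
F_+(s)=F(x(s)),\qquad F_-(se^{-i\pi})=F(x(-s)),\qquad s>t_0 .
\end{equation}

The next lemma separates $F$ from its complex conjugate. This is done in \cite{XZZ,N15} for the leading term
by comparing two radii, and in \cite{N24,NN} for the whole expansion of a radiating solution.
Here it is convenient to let the radius become complex.

\begin{lemma}\label{lem-phase}
If $\Im F(x(s))=0$ for all $s>t_0$, then $F(x(s))=0$ for all $s>t_0$.
\end{lemma}

\begin{proof}
Consider $F_+$ in the half-plane $\Re t\ge2t_0$, $|\arg t|<\pi/2$. It is real on the real axis, so
$|F_+(\bar t)|=|F_+(t)|$. Applying (\ref{eq-phi}) at whichever of $t,\bar t$ lies in the upper half-plane gives
$|F_+(t)|\le Ce^{-2k|\Im t|}$. Hence $F_+$ is bounded and
\[
\int_\R\frac{\log|F_+(2t_0+iy)|}{1+y^2}\,dy=-\infty .
\]
A bounded holomorphic function in a half-plane with this property is zero \cite[Chapter III]{Ko}.
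\end{proof}

The following lemma is the central step of the paper.

\begin{lemma}\label{lem-line}
If $\Im F(x(s))=0$ for all real $s$ with $|s|>t_0$, then $\beta(\Psi_x,\Psi_x)=0$ at every point $x$ of the line.
\end{lemma}

\begin{proof}
Lemma \ref{lem-phase}, applied to $\theta$ and to $-\theta$, gives $F(x(s))=0$ for $|s|>t_0$.
By (\ref{eq-ends}) and the identity theorem, $F_+=F_-=0$ on $\Lambda$. Thus $E=-F_0$ by (\ref{eq-split}).
In $F_0$ the two exponential factors of (\ref{eq-phi}) cancel, so
\[
|E(t)|\le C|t|^{1-n}\qquad\mbox{for }\Re t\ge0,\ |t|>t_0 .
\]
Replacing $\theta$ by $-\theta$ replaces $E(t)$ by $E(-t)$. The same bound therefore holds for $\Re t\le0$.
By Liouville's theorem $E\equiv0$, and the claim follows from (\ref{eq-E}).
\end{proof}

For admissible $V_1,V_2$ and $q\in L^2(D)$, not necessarily equal to $V_1-V_2$, define
\begin{equation}\label{eq-Fq}
\beta_q(f,g):=\int_Dq\,T_{V_1}f\;T_{V_2}g\,dz,\qquad F_q(x,k):=\beta_q(\Phi_x,\Phi_x),\qquad
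a(d,d'):=\beta_q(e_d,e_{d'}).
\end{equation}
By Lemma \ref{lem-id},
\begin{equation}\label{eq-diff}
F_q=B_{V_2}-B_{V_1}\qquad\mbox{if }q=V_1-V_2 .
\end{equation}

\begin{lemma}\label{lem-lin}
Let $X$ be a determining set. Assume that $q\in L^\infty(D)$, or that $n=3$ and $q\in L^2(D)$.
\begin{enumerate}
\item[(i)] If $\Im F_q(\cdot,k)=0$ on $X$, then for every continuous function $g$ on $\{|\sigma|\le2\}$,
\begin{equation}\label{eq-mean}
\int_{\Sp^{n-1}}\int_{\Sp^{n-1}}a(d,d')\,g(d+d')\,ds(d)ds(d')=0 .
\end{equation}
\item[(ii)] If the hypothesis of (i) holds for an unbounded set of $k>0$, then $q=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Since $X$ is determining, $\Im F_q(\cdot,k)=0$ in $D_e$. Apply Lemma \ref{lem-line} to all lines through
the origin. By (\ref{eq-Psi}),
\[
0=\beta_q(\Psi_x,\Psi_x)=c_n^2\iint a(d,d')e^{-ik(d+d')\cdot x}ds(d)ds(d'),\qquad x\in\R^n .
\]
So the image of the measure $a\,ds\,ds$ under $(d,d')\mapsto d+d'$ has zero Fourier transform. This image
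measure therefore vanishes, which is (\ref{eq-mean}).

(ii) Write $u_1=T_{V_1}e_d$ and $u_2=T_{V_2}e_{d'}$. By (\ref{eq-Agmon}) and the Neumann series, $u_1-e_d$ and
$u_2-e_{d'}$ are $O(k^{-1})$ in $L^2(D)$ as $k\to\infty$, uniformly in $d,d'$. Hence
\[
u_1u_2-e_de_{d'}=(u_1-e_d)u_2+e_d(u_2-e_{d'})
\]
is $O(k^{-1})$ in $L^1(D)$. If $n=3$, then $|\Phi_y(z)|=(4\pi|y-z|)^{-1}$, so $u_2=e_{d'}-R_k(V_2u_2)$ is
uniformly bounded and the estimate holds in $L^2(D)$. Under either assumption on $q$ we obtain
\[
|a(d,d')-\hat q(k(d+d'))|\le Ck^{-1}.
\]
Fix $\xi\in\R^n$ and take a large $k>|\xi|/2$ in the given set. Let $g\ge0$ be positive at $\xi/k$ and
supported close to that point. Since $\xi/k$ is a sum of two unit vectors, $g$ can be normalized so that
$\iint g(d+d')\,ds\,ds=1$. Then (\ref{eq-mean}) gives
\[
\Big|\iint\hat q(k(d+d'))\,g(d+d')\,ds(d)ds(d')\Big|\le Ck^{-1}.
\]
Shrinking the support of $g$ yields $|\hat q(\xi)|\le Ck^{-1}$. Letting $k\to\infty$ gives $\hat q(\xi)=0$.
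\end{proof}

We can now prove our main result.

\begin{theorem}\label{thm-main}
Let $V_1,V_2$ be admissible, let $X\subset D_e$ be a determining set and let $\mathcal I\subset(0,\infty)$.
Suppose that one of the following holds:
\begin{enumerate}
\item[(i)] $n=2$ and $\mathcal I$ consists of one wave number;
\item[(ii)] $n\ge3$, and $\mathcal I$ is unbounded or has an accumulation point in $(0,\infty)$.
\end{enumerate}
If $\Im B_{V_1}=\Im B_{V_2}$ on $X\times\mathcal I$, then $V_1=V_2$.
\end{theorem}

\begin{proof}
Let $q=V_1-V_2$. By (\ref{eq-diff}), $\Im F_q=0$ on $X\times\mathcal I$.

In case (ii), if $\mathcal I$ has an accumulation point in $(0,\infty)$, then $\Im F_q=0$ on
$X\times(0,\infty)$ by analyticity in $k$. We may thus assume that $\mathcal I$ is unbounded, and Lemma
\ref{lem-lin}(ii) gives $q=0$.

In case (i), Lemma \ref{lem-id} shows that $a(d,d')=\tau_{V_1}(e_d,e_{d'})-\tau_{V_2}(e_d,e_{d'})$ and that $a$
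is symmetric. In the plane, a nonzero sum $d+d'$ of two unit vectors determines the unordered pair
$\{d,d'\}$. Therefore
\[
g(d+d'):=|d+d'|\,\ov{a(d,d')}
\]
is a well-defined function on the disk $\{|\sigma|\le2\}$. It is continuous, because the sum map from the compact
set $\Sp^1\times\Sp^1$ onto the disk is a quotient map. Now (\ref{eq-mean}) becomes
$\iint|d+d'|\,|a(d,d')|^2ds\,ds=0$. Hence $a=0$, the far-field patterns agree, and $V_1=V_2$ by Theorem
\ref{thm-full}.
\end{proof}

\begin{remark}
Theorem \ref{thm-main} applies a fortiori to the full data $B_V$. By (\ref{eq-int}), it also shows that a real
potential is determined by the mean intensity $\int|u(x,d)|^2ds(d)$ on $X\times\mathcal I$.
By Lemma \ref{lem-sets}(iii), two different potentials can have the same data on only finitely many of the
concentric spheres in a closed shell contained in $D_e$.
\end{remark}

A hyperplane is not a determining set. It is, however, a union of lines, and this is enough to distinguish
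any potential from zero.

\begin{theorem}\label{thm-flat}
Let $n\ge2$, fix $k>0$, and let $\Pi$ be a hyperplane disjoint from the convex hull $K$ of $\ov D$.
If $V$ is admissible and $\Im B_V(\cdot,k)=0$ on a nonempty relatively open subset of $\Pi$, then $V=0$.
\end{theorem}

\begin{proof}
By analyticity $\Im B_V=0$ on $\Pi$. Lemma \ref{lem-line} with $\beta=\tau_V$ gives $\tau_V(\Psi_x,\Psi_x)=0$
for $x\in\Pi$. Put $w=T_V\Psi_x$. Since $\Psi_x$ is real, $\Psi_x=\ov w+\ov{R_k(Vw)}$ in $D$. Using
(\ref{eq-Psi}) we find
\[
0=\Im\tau_V(\Psi_x,\Psi_x)=\int_D\Im V\,|w|^2dz-c_n\int_{\Sp^{n-1}}|\tau_V(e_d,\Psi_x)|^2ds(d).
\]
As $\Im V\le0$, it follows that $\tau_V(\Psi_x,e_d)=\tau_V(e_d,\Psi_x)=0$ for all $x\in\Pi$ and all $d$.

Fix $d$, let $f=VT_Ve_d$, and denote reflection in $\Pi$ by a star. The function
$H(x):=\int(f+f^*)\Psi_x\,dz$ solves the Helmholtz equation in $\R^n$. It vanishes on $\Pi$ and is even with
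respect to $\Pi$, so its Cauchy data on $\Pi$ are zero and $H\equiv0$. By (\ref{eq-Psi}), the Fourier transform
of $f+f^*$ vanishes on $\{|\xi|=k\}$. Rellich's lemma then gives $R_kf=-R_kf^*$ outside the disjoint compact
convex sets $K$ and $K^*$. The function equal to $R_kf$ off $K$ and to $-R_kf^*$ off $K^*$ is thus an entire
radiating solution, and so it is zero. Hence $u^\infty(\cdot,d)=0$ for every $d$, and $V=0$ by Theorem
\ref{thm-full}.
\end{proof}

Finally, let $n=3$ and consider the time-domain data of \cite{RU15}. Let $W_V(x,t)$ be the value at $z=x$ of
the scattered part of the causal solution of $(\pa_t^2-\Delta_z+V)U=\delta(z-x)\delta(t)$. Equivalently,
$W_V(x,\cdot)$ is the distribution supported in $t\ge0$ whose Laplace transform is $B_V(x,i\kappa)$ for large
$\Re\kappa$. The latter is well defined and bounded, since $\|R_{i\kappa}\|_{L^\infty\to L^\infty}\le(\Re\kappa)^{-2}$.

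\begin{theorem}\label{thm-time}
Let $n=3$ and let $X\subset D_e$ be nonempty and open. There is $T>0$, depending only on $D$ and $X$, such that
any two admissible potentials with $W_{V_1}=W_{V_2}$ for $x\in X$ and $t<T$ coincide.
\end{theorem}

\begin{proof}
We may assume that $X$ is a ball with closure in $D_e$. Let $q=V_1-V_2$. Below, $C$ may depend on $V_1,V_2$
and $T$ but not on $\kappa$, whereas $\mu_1,\mu_2,C_0>0$ depend only on $D$ and $X$.

For $\Re\kappa\ge\kappa_0$, with $\kappa_0$ large, the forms $\beta_q$ at $k=i\kappa$ are uniformly bounded.
For $x\in X$, the function $F_q(x,i\kappa)/\kappa$ is therefore bounded in the Hardy space $H^2$ of this
half-plane, and its inverse Laplace transform is supported in $[T,\infty)$. By the Paley--Wiener theorem,
\[
|F_q(x,i\kappa)|\le Ce^{-\kappa T/2}\qquad\mbox{for $x\in X$ and large real $\kappa$}.
\]
For such $\kappa$, the function $F_q(\cdot,i\kappa)$ is holomorphic and bounded, uniformly in $\kappa$, in a
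fixed complex neighbourhood of any compact subset of $D_e$. Indeed, the continuation of $|x-z|$ has positive
real part there. Take $x_0=0$ and the corresponding $t_0$. The two-constants theorem, applied on lines through
a finite chain of balls in $D_e$, gives
\begin{equation}\label{eq-shell}
|F_q(x,i\kappa)|\le Ce^{-\mu_1\kappa T},\qquad 3t_0\le|x|\le5t_0 .
\end{equation}

Now use the splitting (\ref{eq-split}) on the line $x(t)=t\theta$, with $\beta=\beta_q$ and
$h_\pm(r)=e^{\mp\kappa r}/(4\pi r)$. Facts (a) and (b) still hold, and all terms are single-valued in $|t|>t_0$.
We have $|F_\pm|\le Ce^{C_0\kappa}$ for $2t_0\le|t|\le6t_0$. By (\ref{eq-ends}), $F_\pm$ satisfies the bound
(\ref{eq-shell}) on the segment $\pm[3t_0,5t_0]$. The two-constants theorem in the slit annulus yields
\[
|F_\pm(t)|\le Ce^{(C_0-\mu_2T)\kappa},\qquad|t|=4t_0 .
\]
Since $E$ is entire and $F_0(t)=O(|t|^{-2})$ at infinity, Cauchy's formula gives
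\[
F_0(t)=\frac1{2\pi i}\oint_{|\zeta|=4t_0}\frac{F_+(\zeta)+F_-(\zeta)}{t-\zeta}\,d\zeta,\qquad t>4t_0 .
\]
Choose $T>C_0/\mu_2$. Then $F_0(t)\to0$ as $\kappa\to\infty$.

We compute this limit in another way. Let $x=t\theta$ and $r(z)=|x-z|$. Then
$e^{\pm\kappa r}T_{V_j}e^{\mp\kappa r}=(I+K_{j,\pm})^{-1}$, where $K_{j,\pm}$ has the kernel
\[
\frac{V_j(z')}{4\pi|z-z'|}\exp\big(-\kappa|z-z'|\pm\kappa(r(z)-r(z'))\big).
\]
We have $|r(z)-r(z')|<|z-z'|$ unless $x,z,z'$ are collinear. By dominated convergence, the Hilbert--Schmidt
norm of $K_{j,\pm}$ on $L^2(D)$ tends to zero. Thus $e^{\pm\kappa r}T_{V_j}\varphi_\pm(t)\to(4\pi r)^{-1}$ in
$L^2(D)$, and
\[
0=\lim_{\kappa\to\infty}F_0(t)=\frac1{8\pi^2}\int_D\frac{q(z)}{|x-z|^2}\,dz,\qquad|x|>4t_0 .
\]
By a theorem of M. Riesz \cite{Ri}, a bounded, compactly supported function on $\R^3$ is zero if its convolution
with $|x|^{-2}$ vanishes outside a ball. Hence $q=0$.
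\end{proof}

\section{Stability for the inverse backscattering problem}\label{sec3}

In this section $n=3$. Let $\G$ be the boundary of a smooth bounded domain $\Omega\supset\ov D$. By a
\emph{$\delta$-deformation} of $\G$ we mean a surface $\G'=\psi(\G)$, where $\psi$ is a smooth diffeomorphism of
$\R^3$ with $\|\psi-\mathrm{id}\|_{C^1}\le\delta$. Fix a smooth, compactly supported vector field $\eta$ which
equals the outward normal $\nu$ on $\G$. Choose $\delta_0>0$ so small that all $\delta_0$-deformations lie in
one compact set $N\subset D_e$, bound domains $\Omega'\supset\ov D$, and satisfy $\eta\cdot\nu\ge1/2$.

For $M>0$ let $\mathcal V_M$ be the set of real potentials which vanish outside $D$ and satisfy
$\|V\|_{W^{2,\infty}(\R^3)}\le M$. Given $k_0>0$, we measure the data in the norm
\[
\|f\|_{\G'}^2:=\int_{k_0}^\infty\int_{\G'}k^2|f(x,k)|^2ds(x)\,dk .
\]
We shall compare the data with the spherical means
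\[
m_q(x,r):=\frac1{4\pi}\int_{\Sp^2}q(x+r\omega)\,ds(\omega),\qquad r>0 .
\]
If $x\in N$ and $q$ is supported in a small fixed neighbourhood of $\ov D$, then $m_q(x,\cdot)$ is supported in a
fixed interval $[r_0,r_1]\subset(0,\infty)$.

The first lemma combines time reversal, as in \cite{FPR}, with the boundary estimate of \cite{LLT}. We give
the proof because the constant must be uniform in the surface.

\begin{lemma}\label{lem-means}
There is $C>0$ such that, for all $\delta_0$-deformations $\G'$ and all real $q\in H^1(\R^3)$ supported in $\ov D$,
\begin{align}
\|m_q\|^2_{L^2(\G'\times\R_+)}&\le C\|q\|_{L^2}\|q\|_{H^{-1}(\R^3)},\label{eq-m1}\\
\|q\|_{L^2}&\le C\|\pa_rm_q\|_{L^2(\G'\times\R_+)}.\label{eq-m2}
\end{align}
\end{lemma}

\begin{proof}
By mollification and the trace theorem we may assume that $q$ is smooth. Let $T$ exceed the diameters of all
the domains $\Omega'$. The function $v(x,t):=t\,m_q(x,t)$ solves the free wave equation with $v=0$ and $\pa_tv=q$
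at $t=0$. Its Fourier transform in $x$ is $|\xi|^{-1}\sin(t|\xi|)\hat q(\xi)$. Hence
$\|v(\cdot,t)\|_{L^2}\le C\|q\|_{H^{-1}}$ and $\|v(\cdot,t)\|_{H^1}\le C\|q\|_{L^2}$ for $0\le t\le T$. Also,
\[
\int_{\G'}v^2ds\le2\int_{\Omega'}\operatorname{div}(\eta v^2)\,dx\le C\|v\|_{L^2}\|v\|_{H^1}.
\]
Dividing by $t^2$ and integrating over $[r_0,T]$ proves (\ref{eq-m1}).

Next, $w:=\pa_tv$ has initial data $(q,0)$ and vanishes in $\Omega'$ for $t\ge T$. Let $\phi$ solve the wave
equation in $\Omega'$ with zero Dirichlet values and initial data $(0,q)$. Green's formula gives
\[
\|q\|_{L^2}^2=-\int_0^T\!\!\int_{\G'}w\,\pa_\nu\phi\,ds\,dt .
\]
Multiplying the equation for $\phi$ by $\eta\cdot\nabla\phi$ gives
\begin{align*}
\frac12\int_0^T\!\!\int_{\G'}(\eta\cdot\nu)|\pa_\nu\phi|^2ds\,dt
&=\Big[\int_{\Omega'}\phi_t\,\eta\cdot\nabla\phi\,dx\Big]_0^T\\
&\quad+\int_0^T\!\!\int_{\Omega'}\Big(\frac{\operatorname{div}\eta}2\big(\phi_t^2-|\nabla\phi|^2\big)
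+\nabla\phi\cdot(\nabla\eta)\nabla\phi\Big)dx\,dt .
\end{align*}
By conservation of energy, the right-hand side is at most $C\|q\|_{L^2}^2$, with $C$ depending only on $\eta$
and $T$. Therefore $\|q\|_{L^2}\le C\|w\|_{L^2(\G'\times(0,T))}$. Since $w=m_q+t\pa_tm_q$ and $m_q(x,0)=0$ on
$\G'$, Poincar\'e's inequality in $t$ gives (\ref{eq-m2}).
\end{proof}

Denote the integral of $V$ over the segment from $x$ to $z$ by
\[
p_V(x,z):=|z-x|\int_0^1V(x+s(z-x))\,ds .
\]
For a bounded weight $p(x,z)$ we write $m_{pq}(x,r)$ for the spherical mean of $p(x,\cdot)q$ centred at $x$.
The Cauchy--Schwarz inequality gives
\begin{equation}\label{eq-m3}
\int_0^\infty|m_{pq}(x,r)|^2dr\le C\|p\|^2_{L^\infty(N\times D)}\|q\|^2_{L^2(D)},\qquad x\in N .
\end{equation}
The proof of the next lemma is postponed to Appendix \ref{app}.

\begin{lemma}\label{lem-hf}
There are $k_1,C>0$ with the following property. If $V_1,V_2\in\mathcal V_M$, $p=p_{V_1}+p_{V_2}$, $q\in L^2(D)$
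is real, $x\in N$ and $k\ge k_1$, then
\[
\Big|8\pi k\,\Im\Big(F_q(x,k)-\int_Dq\,\Phi_x^2\,dz\Big)+\int_0^\infty\cos(2kr)\,m_{pq}(x,r)\,dr\Big|
\le\frac Ck\|q\|_{L^2}.
\]
\end{lemma}

We combine these estimates with Lemma \ref{lem-lin} by a compactness argument. Deriving stability from
injectivity and an estimate modulo compact terms is a familiar scheme; see \cite{SU09} for its use in
backscattering.

\begin{theorem}\label{thm-stab}
Suppose that the smooth closed surface $\G$ is not real-analytic, and let $M,k_0>0$. Then there are
$\delta,C>0$ such that
\begin{equation}\label{eq-stab}
\|V_1-V_2\|_{L^2(\R^3)}\le C\,\|\Im B_{V_1}-\Im B_{V_2}\|_{\G'}
\end{equation}
for all $V_1,V_2\in\mathcal V_M$ and all $\delta$-deformations $\G'$ of $\G$.
\end{theorem}

\begin{proof}
Suppose not. Then there are surfaces $\G_l=\psi_l(\G)$ with $\psi_l\to\mathrm{id}$ in $C^1$, and pairs
$V_{1,l}\ne V_{2,l}$ in $\mathcal V_M$, for which (\ref{eq-stab}) fails with $C=l$. Put
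\[
q_l:=\frac{V_{1,l}-V_{2,l}}{\|V_{1,l}-V_{2,l}\|_{L^2}},
\]
and let $F^l$ be the function (\ref{eq-Fq}) formed with $q_l,V_{1,l},V_{2,l}$. By (\ref{eq-diff}),
$\|\Im F^l\|_{\G_l}\to0$. Passing to a subsequence, we may assume that $V_{j,l}\to V_j\in\mathcal V_M$ uniformly
and that $q_l\rightharpoonup q$ weakly in $L^2(D)$.

{\bf Step 1.} We show that $q=0$. For fixed $k$, $T_{V_{j,l}}\to T_{V_j}$ in the operator norm on $C(\ov D)$.
Hence $F^l(\psi_l(x),k)\to F_q(x,k)$ for all $x\in\G$ and $k>0$. By Fatou's lemma and continuity,
$\Im F_q=0$ on $\G\times[k_0,\infty)$. Lemmas \ref{lem-sets}(ii) and \ref{lem-lin}(ii) give $q=0$.

{\bf Step 2.} Let $p_l=p_{V_{1,l}}+p_{V_{2,l}}$. We show that
\begin{equation}\label{eq-step2}
\|m_{p_lq_l}\|_{L^2(\G_l\times\R_+)}\to0 .
\end{equation}
For each multi-index $\gamma$, the functions $z^\gamma q_l$ are supported in $\ov D$ and tend to zero weakly in
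$L^2$. They therefore tend to zero in $H^{-1}(\R^3)$. By (\ref{eq-m1}), the limit (\ref{eq-step2}) holds with
$p_l$ replaced by any fixed real polynomial in $(x,z)$. The functions $p_l$ converge uniformly on $N\times\ov D$
to a continuous function, which can be approximated uniformly by polynomials. Now (\ref{eq-step2}) follows
from (\ref{eq-m3}).

{\bf Step 3.} Using polar coordinates and integrating by parts, we get
\[
A_l(x,k):=8\pi k\,\Im\int_Dq_l\Phi_x^2\,dz=2k\int_0^\infty\sin(2kr)\,m_{q_l}\,dr
=\int_0^\infty\cos(2kr)\,\pa_rm_{q_l}\,dr .
\]
By Plancherel's theorem for the cosine transform and (\ref{eq-m2}),
\begin{equation}\label{eq-lower}
\|A_l\|_{L^2(\G_l\times\R_+)}\ge c>0\qquad\mbox{for all large }l .
\end{equation}
Fix $L\ge\max(k_0,k_1)$. The functions $\Phi_x^2$ with $x\in N$ and $0\le k\le L$ form a compact subset of
$L^2(D)$. Since $q_l\rightharpoonup0$, we have $A_l\to0$ uniformly on $N\times[0,L]$. For $k\ge L$, Lemma
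\ref{lem-hf} and Plancherel's theorem give
\[
\|A_l\|_{L^2(\G_l\times(L,\infty))}\le8\pi\|\Im F^l\|_{\G_l}+C\|m_{p_lq_l}\|_{L^2(\G_l\times\R_+)}+CL^{-1/2}.
\]
With (\ref{eq-step2}), this shows that $\limsup_l\|A_l\|_{L^2(\G_l\times\R_+)}\le CL^{-1/2}$, where $C$ is
independent of $L$. For large $L$ this contradicts (\ref{eq-lower}).
\end{proof}

\begin{remark}
The right-hand side of (\ref{eq-stab}) is finite, by Lemma \ref{lem-hf}, (\ref{eq-m3}) and the trace theorem.
Every real-analytic surface becomes non-analytic after an arbitrarily small smooth bump is added. Hence, for
each $M$, estimate (\ref{eq-stab}) holds on a set of smooth surfaces enclosing $\ov D$ which is open and dense
in the $C^1$ topology. In particular, it holds on some real-analytic surfaces arbitrarily close to any
sphere enclosing $\ov D$. The proof gives no explicit values for $C$ or $\delta$.
\end{remark}

\section{Conclusion}\label{sec4}

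We have shown that point-source backscattering data, and even their imaginary part, determine every bounded,
real or absorbing potential when they are given on an open set or on any smooth, non-analytic hypersurface.
In the plane one frequency suffices. In three dimensions we have also proved uniqueness from finite-time data on
open sets, and Lipschitz stability for an open and dense set of closed surfaces. All these results rest on
the splitting (\ref{eq-split}), in which the backscattering data at the two ends of a line determine a
forward-scattering term.

Three questions are not answered here. The first is uniqueness on a prescribed real-analytic surface, such as
the sphere of \cite{RU15}, together with the far-field problem. The second is whether one frequency suffices
for $n\ge3$, where (\ref{eq-mean}) controls only averages of the far-field pattern over spheres of dimension
$n-2$. The third is the optimal observation time in Theorem \ref{thm-time}.

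\appendix
\section{The geometrical optics expansion and proof of Lemma \ref{lem-hf}}\label{app}

Let $V\in\mathcal V_M$ and $x\in N$. Write $r=|z-x|$, $\Phi=\Phi_x=e^{ikr}/(4\pi r)$ and $P=p_V(x,\cdot)$.
All constants below depend only on $D$, $N$ and $M$.

The function $P$ belongs to $W^{2,\infty}(\R^3)$ and satisfies $\pa_rP=V$. It vanishes for $r<r_0$ and is
homogeneous of degree zero in $z-x$ for $r>r_1$. Hence
\[
(-\Delta-k^2)(\Phi P)=-2ik\,V\Phi+g,\qquad g:=\Phi\Big(\frac{2V}r-\Delta P\Big),\qquad
|g(z)|\le C(1+|z|)^{-3}.
\]
Moreover, $\Phi P=O(r^{-1})$ and $(\pa_r-ik)(\Phi P)=O(r^{-2})$ at infinity. Green's representation formula on
large balls therefore gives $\Phi P=R_k(-2ikV\Phi+g)$, the integral being absolutely convergent. It follows
that
\[
(I+R_kV)\Big(\Phi+\frac{\Phi P}{2ik}\Big)=\Phi+\frac1{2ik}R_k(g+V\Phi P).
\]
By (\ref{eq-Agmon}), the last term is $O(k^{-2})$ in $L^2(D)$, and there is $k_1\ge1$ such that
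$\|T_V\|_{L^2(D)\to L^2(D)}\le2$ for $k\ge k_1$. Thus
\begin{equation}\label{eq-go}
\Big\|T_V\Phi-\Phi\Big(1+\frac P{2ik}\Big)\Big\|_{L^2(D)}\le Ck^{-2},\qquad\|T_V\Phi\|_{L^\infty(D)}\le C .
\end{equation}
The second bound follows from $T_V\Phi=\Phi-R_k(VT_V\Phi)$ and the Cauchy--Schwarz inequality.

Multiplying the expansions (\ref{eq-go}) for $V_1$ and $V_2$, we obtain
\[
\Big\|T_{V_1}\Phi\;T_{V_2}\Phi-\Phi^2\Big(1+\frac{p(x,\cdot)}{2ik}\Big)\Big\|_{L^2(D)}\le Ck^{-2}.
\]
Integrating against $q$ and using polar coordinates gives
\[
\Big|F_q(x,k)-\int_Dq\,\Phi^2dz-\frac1{8\pi ik}\int_0^\infty e^{2ikr}m_{pq}(x,r)\,dr\Big|\le Ck^{-2}\|q\|_{L^2}.
\]
Since $m_{pq}$ is real, the lemma follows on multiplying by $8\pi k$ and taking imaginary parts. \qed

\end{document}
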